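\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\TT{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sx}{\mathcal{S}}
\newcommand{\Rl}{\mathcal{R}}
\newcommand{\sesH}{\mathcal{C}}
\newcommand{\Cs}{C_{\rm stab}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Irreducibility of Fermi curves and stability of the heterogeneous Helmholtz equation in planar crystals with defects}
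\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study waves in a two-dimensional periodic medium with an arbitrary local defect. The coefficients are real and only bounded and measurable. We prove that the complex Fermi curve of the periodic background is irreducible at every real spectral parameter other than the endpoints of the spectral bands. For real spectral parameters, this settles the planar case of a conjecture of Kuchment and Vainberg. We deduce that no local defect can create an eigenvalue in the interior of a band. We then consider the Helmholtz impedance problem on a sample of size $N$. Its stability constant grows at most polynomially in $N$ at every frequency, except at the eigenfrequencies of the defect in the band gaps, where it grows at least exponentially. This verifies, for finite photonic crystals, the stability hypothesis that underlies the analysis of approximate component mode synthesis and other multiscale methods.
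\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the heterogeneous Helmholtz equation
\begin{alignat}{2}
-\Div(a\nabla u)-\kappa^2u&=f &\quad&\text{in }\Omega_N=(-N,N)^2,\label{eq:model}\\
a\nabla u\cdot\mathbf{n}-i\omega\beta u&=g &\quad&\text{on }\partial\Omega_N,\label{eq:model_bc}
\end{alignat}
for large $N\in\NN$, and its counterpart in the whole plane. Here $\omega>0$ is the angular frequency, $\kappa=\omega/c$, and $\mathbf{n}$ is the outer normal. The material coefficients $a$ and $c$ may be discontinuous. Outside a bounded set, the defect, they are periodic with respect to $\ZZ^2$. This is the standard model for both polarizations of light in a two-dimensional photonic crystal with a cavity \cite{Joannopoulos}. After rescaling to a fixed square, it is a problem with frequency $N\omega$ and with coefficients that oscillate on the scale of the wavelength.

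In a band gap of the crystal, a defect can trap a wave \cite{FigotinKlein}. Inside a band, every wave is expected to leak out. We prove that this is so, and we quantify it in terms of the norm $\Cs(N)$ of the solution operator of \eqref{eq:model}--\eqref{eq:model_bc}.

\subsection{Literature overview}

Giammatteo, Heinlein and Schlottbom \cite{GHS} analyzed the approximate component mode synthesis (ACMS) method for the heterogeneous Helmholtz equation, with photonic crystals as the intended application. Large crystals with defects were then simulated in \cite{GHLS}. The number of edge modes that their theory requires is proportional to $\Cs$, and this constant is left undetermined. The resolution conditions of other multiscale methods involve $\log\Cs$, and polynomial growth of $\Cs$ is commonly assumed; see \cite{CHW,MAS,Peterseim}.

For rough planar coefficients, $\Cs$ is finite by unique continuation \cite{GrahamSauter}, but that argument gives no rate. Explicit bounds hold under radial monotonicity conditions \cite{GPS}, which nonconstant periodic media violate, and for certain layered media \cite{ChaumontSpence}. Coefficients that oscillate with the wavelength can cause exponential growth \cite{SauterTorres}. Polynomial bounds for general scatterers hold after removing an unspecified set of frequencies of small measure \cite{LSW}, so they do not apply at a prescribed frequency.

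Behind the stability question lies a problem of spectral theory: can a local perturbation of a periodic operator have an eigenvalue inside a band? Kuchment and Vainberg \cite{KV} showed that the answer is negative for Schr\"odinger operators in dimensions two and three, provided the complex Fermi variety is irreducible. They conjectured that irreducibility holds apart from exceptional values of the spectral parameter; see also \cite[Section~5]{Kuchment}. It is known for separable potentials \cite{BKT,KV}, and Liu \cite{Liu} proved the analog for discrete Schr\"odinger operators. On periodic graphs with reducible Fermi varieties, embedded eigenvalues do occur \cite{Shipman}. For line defects, which lead to a different problem, we refer to \cite{HoangRadosz}.

The earlier work closest to ours concerns the planar operator $-\Delta+V_0$. Kn\"orrer and Trubowitz \cite{KT} proved that its Bloch variety is irreducible. Krichever \cite{Krichever} and Feldman, Kn\"orrer and Trubowitz \cite{FKT} showed that, for sufficiently regular $V_0$, its Fermi curve consists near infinity of two sheets joined by handles. This already limits the number of components to two. These arguments treat the potential as a small perturbation at large complex quasimomentum, which is not possible for a discontinuous leading coefficient. Even the results of \cite{BirmanSuslina,ShargorodskySobolev}, which ensure that the Fermi variety is a proper subvariety, assume Sobolev regularity of $\det a$.

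\subsection{Our contribution and outline}

We allow arbitrary real, symmetric, uniformly elliptic and measurable coefficients. Our main result, Theorem~\ref{thm:fermi}, states that the Fermi curve is irreducible at every real spectral parameter that is not an endpoint of a band. At an endpoint it has at most two components, and two can occur. Irreducibility of the Bloch variety follows in Corollary~\ref{cor:bloch}.

We draw two conclusions for crystals with defects. By Theorem~\ref{thm:embedded}, there are no eigenvalues in the interior of any band. By Theorem~\ref{thm:stability}, $\Cs(N)$ is polynomially bounded on the whole spectrum of the crystal, including band edges and van Hove singularities. In the gaps it is bounded, except at the eigenfrequencies of the defect. Corollary~\ref{cor:acms} then gives a resolution condition for the ACMS method that assumes neither stability nor smoothness near the interface.

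In place of perturbation theory we use the topology of nodal sets. We show that real combinations of rapidly growing Bloch solutions have dense nodal sets without singular points. This forces the logarithmic projection of the Fermi curve to be two-to-one near infinity, away from the real points, and a degree argument completes the proof.

Several ideas are borrowed. The comparison solutions in Section~\ref{sec:max} are those of Astala and P\"aiv\"arinta \cite{AP}. The removal of the potential in Section~\ref{sec:potential} and the argument in Section~\ref{sec:decay} are adapted from Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN}. The two-to-one property is modeled on the Harnack curves of planar dimer models \cite{KOS}. The passage from irreducibility to super-exponential decay follows \cite{KV}.

Section~\ref{sec:prelim} fixes the setting and collects the tools. Section~\ref{sec:growth} treats solutions of fast growth or decay, and Section~\ref{sec:fermi} establishes irreducibility. Defects, stability and the ACMS method are the subject of Section~\ref{sec:defects}.

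\section{Preliminaries}\label{sec:prelim}

We identify $\RR^2$ with $\CC$ when convenient. We write $B_r(x)$ for open discs, $B_r=B_r(0)$, and $Y=(0,1)^2$. Solutions are weak solutions in $H^1_{\rm loc}$. We use without comment their local boundedness and H\"older continuity, and the inequalities of Caccioppoli and Harnack \cite[Chapter~8]{GT}.

\subsection{Assumptions and variational formulation}

To cover Schr\"odinger operators as well, we include a potential $V$. The following hypotheses hold in the entire paper.

\begin{assumption}\label{ass}
(i) The function $a:\RR^2\to\RR^{2\times2}$ is measurable and symmetric, with $a_{\min}I\le a\le a_{\max}I$ and $a_{\min}>0$. The functions $c,V\in L^\infty(\RR^2)$ are real, and $c\ge c_{\min}>0$.\\
(ii) Outside a disc $B$, the functions $a,c,V$ coincide with $\ZZ^2$-periodic functions $a_0,c_0,V_0$ that satisfy (i).\\
(iii) The function $\beta$ is measurable, and $0<\beta_{\min}\le\beta\le\beta_{\max}$ with bounds independent of $N$.
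\end{assumption}

Let $A=c^2(-\Div a\nabla+V)$ be the self-adjoint operator in $L^2(\RR^2;c^{-2}dx)$ with form domain $H^1(\RR^2)$, and define $A_0$ in the same way. For a fixed $\lambda\in\RR$, we put
\[
\LL u=-\Div(a\nabla u)-qu,\qquad \LL_0u=-\Div(a_0\nabla u)-q_0u,
\]
where $q=\lambda c^{-2}-V$ and $q_0=\lambda c_0^{-2}-V_0$. The Helmholtz equation is the case $V=V_0=0$, $\lambda=\omega^2$.

The weak form of \eqref{eq:model}--\eqref{eq:model_bc} asks for $u\in H^1(\Omega_N)$ such that
\begin{equation}\label{eq:weak}
\sesH(u,v):=(a\nabla u,\nabla v)_{\Omega_N}-(\kappa^2u,v)_{\Omega_N}-i\omega(\beta u,v)_{\partial\Omega_N}=F(v)
\end{equation}
for all $v\in H^1(\Omega_N)$, where $F(v)=(f,v)_{\Omega_N}+(g,v)_{\partial\Omega_N}$. We denote the dual norm of $F$ by $\|F\|_*$. The stability constant $\Cs(N)$ is the smallest number such that $\|u\|_{H^1(\Omega_N)}\le\Cs(N)\|f\|_{L^2(\Omega_N)}$ whenever $g=0$.

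\subsection{Bloch solutions and the Fermi variety}\label{sec:floquet}

We recall some Floquet theory; see \cite{Kuchment}. A \emph{Bloch solution} with multiplier $\rho\in(\CC^*)^2$ is a solution of $\LL_0U=0$ in $\RR^2$ with $U(x+n)=\rho^nU(x)$ for $n\in\ZZ^2$, where $\rho^n=\rho_1^{n_1}\rho_2^{n_2}$. The \emph{Fermi variety} $\F=\F_\lambda$ is the set of multipliers of nonzero Bloch solutions. We write
\[
\Log\rho=(\log|\rho_1|,\log|\rho_2|),\qquad \TT=\Log^{-1}(0),\qquad e^{ik}=(e^{ik_1},e^{ik_2}).
\]

The operators $P(k)=e^{-ik\cdot x}\LL_0e^{ik\cdot x}:H^1_{\rm per}\to H^{-1}_{\rm per}$ are Fredholm of index zero and polynomial in $k\in\CC^2$. We have $e^{ik}\in\F$ if and only if $P(k)$ is not invertible. By reduction to a matrix and Cramer's rule, each point of $\CC^2$ has a neighborhood with a holomorphic function $D$ and a holomorphic operator function $Q$ such that
\begin{equation}\label{eq:cramer}
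Q(k)P(k)=D(k)I,\qquad e^{ik}\in\F\iff D(k)=0.
\end{equation}
Hence $\F$ is empty, a curve (an analytic set of pure dimension one), or all of $(\CC^*)^2$. Since the coefficients are real and $P(k)^*=P(\bar k)$, the set $\F$ is invariant under
\begin{equation}\label{eq:symmetries}
\rho\mapsto\bar\rho\qquad\text{and}\qquad\iota:\rho\mapsto(1/\bar\rho_1,1/\bar\rho_2).
\end{equation}

For real $k$, the operator $A_0$ acting on functions with multiplier $e^{ik}$ has eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\cdots$. They are continuous in $k$ and tend to infinity uniformly. Their ranges are the \emph{bands}, whose union is the spectrum $\sigma(A_0)$. The endpoints of the bands form a discrete set. The set $\F\cap\TT$ is nonempty exactly when $\lambda\in\sigma(A_0)$. It is infinite if $\lambda$ is interior to a band, because a finite set does not disconnect $\TT$.

The Floquet transform and its inverse are
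\begin{equation}\label{eq:floquet}
\hat u(k)=\sum_{n\in\ZZ^2}(e^{-ik\cdot x}u)(\cdot+n),\qquad
u(x)=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}e^{ik\cdot x}\hat u(k)(x)\,dk,
\end{equation}
and $\widehat{\LL_0u}=P\hat u$. If $f\in H^{-1}(\RR^2)$ has compact support, then $\hat f$ is entire, and we define
\[
R_f(\rho)=\big(e^{ik\cdot x}P(k)^{-1}\hat f(k)\big)\big|_Y\in H^1(Y),\qquad\rho=e^{ik}\notin\F.
\]
This is the restriction to $Y$ of the unique function with multiplier $\rho$ that solves $\LL_0U=\sum_n\rho^{-n}f(\cdot+n)$. It therefore depends only on $\rho$, and $R_f(\bar\rho)=\overline{R_f(\rho)}$ for real $f$.

\subsection{Removal of the potential}\label{sec:potential}

We call an open set $G\subset\RR^2$ \emph{$\eps$-thin} if every disc of radius $2\eps$ contains a point $y$ such that all circles $\partial B_s(y)$, $0<s<\eps/4$, meet $\RR^2\setminus G$. The following is a version for rough coefficients of a construction in \cite{LMNN}. It applies to $\LL_0$ as well as to $\LL$.

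\begin{lemma}\label{lem:potential}
There is $\eps_0\in(0,1/4)$ with the following property. For every $\eps_0$-thin set $G$ there is $\varphi\in H^1_{\rm loc}(\RR^2)$ with $1/2\le\varphi\le2$ and $\LL\varphi=0$ in $G$. It is invariant under all translations that preserve $a$, $q$ and $G$. If $u$ is a real solution of $\LL u=0$ in an open set $O$, and $u=0$ on $O\setminus G$, then $w=u/\varphi$ satisfies
\begin{equation}\label{eq:conductivity}
\Div(\varphi^2a\nabla w)=0\quad\text{in }O.
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be $\eps$-thin, $v\in C_c^\infty(G)$ and $x\in\RR^2$, and choose $y\in B_{2\eps}(x)$ as in the definition. Integration along circles gives $\|v\|\le C\eps\|\nabla v\|$ in $L^2(B_{\eps/4}(y))$. The Poincar\'e inequality extends this bound to $B_{3\eps}(x)$. Squaring and integrating over $x$, we obtain
\begin{equation}\label{eq:poincare}
\|v\|_{L^2}\le C\eps\|\nabla v\|_{L^2}\quad\text{for all }v\in H^1_0(G).
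\end{equation}

For bounded $f$ of compact support, let $v=Tf\in H^1_0(G)$ solve $-\Div(a\nabla v)=f$ in $G$. We test with $\eta^2v$, where $\eta(x)=e^{-\delta|x-x_0|/\eps}$ and $\delta>0$ is small in terms of the ellipticity constants. Together with \eqref{eq:poincare}, this yields
\[
\|\eta v\|_{L^2}+\eps\|\nabla(\eta v)\|_{L^2}\le C\eps^2\|\eta f\|_{L^2}\le C\eps^3\|f\|_\infty .
\]
The zero extension of $|v|$ satisfies $-\Div(a\nabla|v|)\le|f|$ in $\RR^2$. The local maximum principle on $B_{2\eps}(x_0)$, for arbitrary $x_0$, then gives $\|Tf\|_\infty\le C\eps^2\|f\|_\infty$. The weighted estimate also shows that $T$ extends to all bounded $f$ by truncation, with convergence in $H^1_{\rm loc}$ to a limit independent of the truncation. For $C\eps_0^2\|q\|_\infty\le1/3$, we define $\varphi$ as the unique bounded solution of $\varphi=1+T(q\varphi)$. It has the stated properties.

Finally, let $\zeta\in C_c^\infty(O)$. The function $u\zeta\in H^1(\RR^2)$ is continuous and vanishes outside $G$, so it belongs to $H^1_0(G)$. We test the equation for $\varphi$ with $u\zeta$ and the equation for $u$ with $\varphi\zeta$. Subtraction gives $\int a(\varphi\nabla u-u\nabla\varphi)\cdot\nabla\zeta\,dx=0$, which is \eqref{eq:conductivity}.
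\end{proof}

\subsection{Quasiregular maps and nodal sets}\label{sec:qr}

We use the following facts from \cite{AIM}. Every measurable $\mu$ with $\|\mu\|_\infty<1$ is the Beltrami coefficient of a quasiconformal homeomorphism of $\CC$. A nonconstant $K$-quasiregular map has the form $S\circ\chi$, where $\chi$ is a $K$-quasiconformal homeomorphism of $\CC$ with the same Beltrami coefficient and $S$ is holomorphic. In particular, the argument principle holds for such maps. The $K$-quasiconformal homeomorphisms of $\CC$ are quasisymmetric, and those fixing $0$ and $1$ form a compact family.

On a simply connected set, a real solution of \eqref{eq:conductivity} has a \emph{stream function} $\tilde w$, defined up to a constant by $\nabla\tilde w=(\varphi^2a\nabla w)^\perp$, where $(y_1,y_2)^\perp=(-y_2,y_1)$. The map
\begin{equation}\label{eq:stoilow}
W=w+i\tilde w=S\circ\chi
\end{equation}
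is $K$-quasiregular, with $K$ depending only on $a_{\min}$ and $a_{\max}$. We fix this $K$.

A disc of radius $\eps_0$ is $\eps_0$-thin. We denote by $\psi$ the positive solution that Lemma~\ref{lem:potential} provides on such a disc. Every real solution is thus locally of the form $u=\psi\re(S\circ\chi)$. This has three familiar consequences; cf.~\cite{Alessandrini}. First, a solution on a connected set that vanishes on an open subset vanishes identically. Second, by the maximum principle for $u/\psi$, a circle of radius less than $\eps_0$ about a zero of $u$ contains a zero, provided $u$ is a solution near the closed disc. Third, if $u\not\equiv0$, its nodal set is locally homeomorphic to that of $\re z^m$ for some $m\ge1$. We call a zero $x$ \emph{singular} if $m\ge2$. This depends only on the nodal set. Whenever that set equals $\{\re S\circ\chi=0\}$ near $x$, the zero is singular if and only if $S'(\chi(x))=0$.

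\section{Solutions of fast growth or decay}\label{sec:growth}

This section contains the analytic part of the proof. It concerns the periodic operator $\LL_0$ only.

\subsection{A weighted maximum principle}\label{sec:max}

Let $\mu$ be real, measurable and supported in $\overline{B_1}$, with $\|\mu\|_\infty<1$. Astala and P\"aiv\"arinta \cite[Theorem~4.2, Lemma~7.1 and Theorem~7.2]{AP} proved the following. For $|\gamma|=1$ and $t>0$, the equation $\bar\partial E=\gamma\mu\,\overline{\partial E}$ has a unique solution $E^\gamma_t\in H^1_{\rm loc}(\CC)$ with $E^\gamma_t(z)=e^{tz}(1+O(1/z))$ as $z\to\infty$. Moreover,
\begin{equation}\label{eq:AP}
E^\gamma_t(z)=\exp\big(t(z+o(1))\big)\quad\text{as }t\to\infty,\text{ uniformly in }z\in\CC\text{ and in }\gamma.
\end{equation}

\begin{lemma}\label{lem:max}
Let $\mu$ be as above and $\delta>0$. For all sufficiently large $t$, every solution of $\bar\partial W=\mu\,\overline{\partial W}$ in a neighborhood of $\overline{B_r}$ satisfies
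\[
\max_{|z|\le r}|W(z)e^{-tz}|\le e^{\delta t}\max_{|z|=r}|W(z)e^{-tz}|.
\]
\end{lemma}

\begin{proof}
For $\alpha\in\CC^*$, the function $E_\alpha=\alpha E_t^{\bar\alpha/\alpha}$ solves the same real-linear equation as $W$. By uniqueness, $E_\alpha=(\re\alpha)E_1+(\im\alpha)E_i$. Let $z_0\in B_r$ with $W(z_0)\ne0$. Since no $E_\alpha$ has a zero, the real-linear map $\alpha\mapsto E_\alpha(z_0)$ is bijective. We choose $\alpha$ with $E_\alpha(z_0)=W(z_0)$.

If $|W|<|E_\alpha|$ on $\partial B_r$, then $E_\alpha-W$ has the same winding number on $\partial B_r$ as $E_\alpha$, namely zero. This contradicts the argument principle, since $E_\alpha-W$ is quasiregular and vanishes at $z_0$. Hence $|W(z)|\ge|E_\alpha(z)|$ at some $z\in\partial B_r$. By \eqref{eq:AP}, $|E_\alpha(z)e^{-tz}|\ge e^{-\delta t}|E_\alpha(z_0)e^{-tz_0}|$ for large $t$, which proves the claim.
\end{proof}

Let $\Phi$ be an isothermal coordinate for $a_0$, that is, a quasiconformal homeomorphism of $\CC$ with $D\Phi\,a_0D\Phi^\top=\sqrt{\det a_0}\,(\det D\Phi)I$; see \cite[Chapter~16]{AIM} and \cite[Lemma~3.1]{ALP}. For a scalar weight $b$ bounded above and below, $\Phi$ transforms $\Div(ba_0\nabla w)=0$ into the isotropic equation with conductivity $(b\sqrt{\det a_0})\circ\Phi^{-1}$.

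\begin{lemma}\label{lem:subharmonic}
Let $u_j$ be real solutions of $\LL_0u_j=0$ in $\RR^2$, let $t_j\to\infty$, and suppose that $t_j^{-1}\log|u_j|$ is locally uniformly bounded above. Define
\[
\Psi(x)=\limsup_{j\to\infty,\;y\to x}t_j^{-1}\log|u_j(y)|.
\]
Then $\Psi\circ\Phi^{-1}$ is subharmonic or identically $-\infty$.
\end{lemma}

\begin{proof}
The function $\Psi$ is upper semicontinuous, and the claim is local. Division by $\psi$ does not change $\Psi$. After this division and the change of variables $\Phi$, we deal with solutions $w_j$ of $\Div(\sigma\nabla w_j)=0$, where $\sigma$ is scalar and independent of $j$.

If the claim fails, there is a quadratic polynomial $p$ with $\Delta p<0$ such that $\Psi-p$ has a finite strict local maximum at some $z_0$ \cite[Section~3.2]{Hormander}. We first arrange a local maximum at which $\nabla p\ne0$. If $\nabla p(z_0)=0$, let $e$ be a unit eigenvector of the Hessian of $p$ with negative eigenvalue, and put $p_s=p+s\,e\cdot(z-z_0)$. For small $s>0$, the maximum of $\Psi-p_s$ over a fixed small disc about $z_0$ is attained at an interior point $z_s$. Comparison with $z_0$ shows that $e\cdot(z_s-z_0)\le0$, and hence $\partial_ep_s(z_s)\ge s$. We replace $p,z_0$ by $p_s,z_s$.

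Now $p=\re S-b|z-z_0|^2$, with $b>0$ and a holomorphic polynomial $S$ such that $S'(z_0)\neq0$. We take $S-S(z_0)$ as a new conformal coordinate and multiply $w_j$ by $e^{-t_j\Psi(z_0)}$. For some $r<1/2$, the $w_j$ are then solutions near $\overline{B_{2r}}$, and
\[
\Psi(0)=0,\qquad\Psi(z)<\re z\quad\text{for }0<|z|\le2r.
\]
By compactness, there is $\delta\in(0,r/6)$ such that $|w_j(z)|\le e^{t_j(\re z-5\delta)}$ for $r/2\le|z|\le2r$ and large $j$.

Let $\tilde w_j$ be the stream function with $\tilde w_j(-r)=0$. It solves $\Div(\sigma^{-1}\nabla\tilde w_j)=0$. For $|z|=r$, we therefore have
\[
\operatorname*{osc}_{B_\delta(z)}\tilde w_j\le C\|\nabla w_j\|_{L^2(B_{2\delta}(z))}\le C\sup_{B_{3\delta}(z)}|w_j|\le Ce^{t_j(\re z-2\delta)}.
\]
We sum these bounds along the shorter arc from $-r$ to $z$, on which the real part increases. Thus $W_j=w_j+i\tilde w_j$ satisfies $|W_j|\le C_\delta e^{t_j(\re z-2\delta)}$ on $\partial B_r$. Moreover, $\bar\partial W_j=\mu\,\overline{\partial W_j}$ in $B_{2r}$, with $\mu=(1-\sigma)/(1+\sigma)$. We extend $\mu$ by zero and apply Lemma~\ref{lem:max}. This gives $\Psi(0)\le-\delta$, a contradiction.
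\end{proof}

\subsection{Density of nodal sets}

For $\xi\in\RR^2$, let $\Sx_\xi$ be the set of all nonzero functions
\begin{equation}\label{eq:S}
u=\re(U_1+U_2+U_3+U_4),
\end{equation}
where each $U_i$ is a Bloch solution, possibly zero, with a multiplier in $\Log^{-1}(\xi)$. For such $u$ there are $\zeta_1,\dots,\zeta_4\in\TT$ with
\begin{equation}\label{eq:translates}
e^{-\xi\cdot n}u(\cdot+n)=\re\sum_{i=1}^4\zeta_i^nU_i\quad\text{for all }n\in\ZZ^2.
\end{equation}

\begin{lemma}\label{lem:dense}
There is $t_0>0$ such that, for $|\xi|\ge t_0$, every $u\in\Sx_\xi$ has a zero in every disc of radius $\eps_0$. In particular, $\{u\ne0\}$ is $\eps_0$-thin.
\end{lemma}

\begin{proof}
Suppose that $t_j=|\xi_j|\to\infty$ and that $u_j\in\Sx_{\xi_j}$ has no zero in $B_{\eps_0}(x_j)$. The set $\Sx_{\xi_j}$ is invariant under lattice translations. We may therefore assume that $x_j\to x_0$, and also that $\xi_j/t_j\to\theta$.

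Put $p_j=e^{-\xi_j\cdot x}u_j$. By \eqref{eq:translates}, the translates of $p_j$ in either coordinate direction satisfy a linear recurrence of order eight whose characteristic roots have modulus one. Its first and last coefficients have modulus one, and the moduli of all coefficients sum to at most $2^8$. We can thus normalize $\max_{[0,8]^2}|p_j|=1$, and then $|p_j(x)|\le Ce^{C|x|}$ with an absolute constant. The function $\Psi$ of Lemma~\ref{lem:subharmonic} consequently satisfies $\Psi(x)\le\theta\cdot x$, with equality at some point.

Let $H$ solve $\Div((\det a_0)^{-1/2}a_0\nabla H)=0$, with $H-\theta\cdot x$ periodic. Then $H\circ\Phi^{-1}$ is harmonic and nonconstant. The function $(\Psi-H)\circ\Phi^{-1}$ is subharmonic and bounded above on $\CC$, so it is a finite constant. Hence $\Psi$ is not constant on any open set. On the other hand, Harnack's inequality for $|u_j|$ shows that $\Psi$ is constant on $B_{\eps_0/2}(x_0)$, a contradiction. The last assertion follows from Section~\ref{sec:qr}.
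\end{proof}

\subsection{Super-exponential decay}\label{sec:decay}

Without periodicity, a real solution in the plane can decay faster than every exponential \cite{KukavicaXu}. On a cylinder this is impossible, because quasiconformal maps of a cylinder are uniformly continuous. The proof follows the scheme of \cite{LMNN}.

\begin{lemma}\label{lem:cylinder}
Let $u$ be a real solution of $\LL_0u=0$ in $\{x_1>0\}$ that is periodic in $x_2$ with period $M\in\NN$. If $e^{tx_1}u$ is bounded in $\{x_1>1\}$ for every $t$, then $u=0$.
\end{lemma}

\begin{proof}
We work on the cylinder $Z=\RR\times(\RR/M\ZZ)$ and suppose that $u\not\equiv0$. Choose a maximal family of disjoint discs $B_{\eps_0}(z_j)$ contained in $\{x_1>0,\ u\ne0\}$. Put
\[
O=\{x_1>0\}\setminus\bigcup_j\overline{B_{\eps_0/4}(z_j)},\qquad G=O\cap\{u\ne0\}.
\]
By maximality, each disc of radius $2\eps_0$ contains a center $z_j$, a zero of $u$, or a point with $x_1\le0$. Hence the lift of $G$ to $\RR^2$ is $\eps_0$-thin. Lemma~\ref{lem:potential} provides a solution $w=u/\varphi$ of \eqref{eq:conductivity} in $O$. On the removed discs we set $w=u$.

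The Beltrami coefficient of the local maps $w+i\tilde w$ is well defined in $O$. We extend it by zero to $Z$, which is conformally equivalent to $\CC^*$. We obtain a $K$-quasiconformal homeomorphism $\chi$ of $Z$, preserving both ends, such that $h=w\circ\chi^{-1}$ is harmonic in $\chi(O)$. The maps $\chi(x+\cdot)-\chi(x)$ correspond to $K$-quasiconformal homeomorphisms of $\CC$ that fix $0$ and $1$. Hence $\chi$ and, likewise, $\chi^{-1}$ are uniformly continuous. In particular, $\chi$ grows at most linearly, and $h(y)$ decays faster than every exponential as $y_1\to\infty$.

Choose $r>0$ with $\chi^{-1}(B_r(y))\subset B_{\eps_0/8}(\chi^{-1}(y))$ for all $y$. Choose $s$ with $\{y_1\ge s\}\subset\chi(\{x_1>2\})$, and set
\[
E=\{y_1\ge s\}\setminus\bigcup_j\chi(B_{\eps_0/2}(z_j)),\qquad
m_0=\sup_{y_1\ge s}|h|e^{ty_1},\qquad m_1=\sup_E|\nabla h|e^{ty_1}.
\]
For $y\in E$, the function $h$ is harmonic in $B_r(y)$. Both weighted functions therefore tend to zero at infinity. By unique continuation, $m_0e^{-ts}\to\infty$ as $t\to\infty$. From now on, $t$ is large.

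Let $y\in\chi(\overline{B_{\eps_0/2}(z_j)})$ with $y_1\ge s$. Harnack's inequality for $u$ in $B_{\eps_0}(z_j)$ gives $|h(y)|\le C|h(y+re_1/2)|$, with $C$ independent of $j$. Thus $|h(y)|e^{ty_1}\le Ce^{-tr/2}m_0$. It follows that $m_0$ is attained at an interior point of $E$. There we have $\partial_1h=-th$, and so $m_1\ge tm_0$.

The function $|\nabla h|e^{ty_1}$ is locally the modulus of a holomorphic function, so $m_1$ is attained at some $y\in\partial E$. Since $m_1e^{-ts}\to\infty$, we have $y_1>s$, and hence $y\in\chi(\partial B_{\eps_0/2}(z_j))$ for some $j$. Then $h$ is harmonic and has no zero in $B_r(y)$, which implies $|\nabla h(y)|\le2|h(y)|/r$. We conclude that $tm_0\le m_1\le2m_0/r$, which is false for large $t$.
\end{proof}

\begin{lemma}\label{lem:entire}
Suppose that $\F\neq(\CC^*)^2$. Let $f\in H^{-1}(\RR^2)$ be real with compact support, and suppose that $R_f$ extends holomorphically to $(\CC^*)^2$. Then $f=\LL_0v$ for some $v\in H^1(\RR^2)$ with compact support.
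\end{lemma}

\begin{proof}
The inverse Floquet transform $v$ of $P^{-1}\hat f$ is real and satisfies $\LL_0v=f$. The functions $v(\cdot+n)|_Y$ are the Laurent coefficients of $R_f$, so their $H^1$-norms decay faster than every exponential. Let $\operatorname{supp}f\subset(-r,r)^2$ with $r\in\NN$. For $M\in\NN$, Lemma~\ref{lem:cylinder} shows that $v_M=\sum_{j\in\ZZ}v(\cdot+jMe_2)$ vanishes for $x_1>r$. Since $v_M\to v$ locally as $M\to\infty$, so does $v$. The half-planes $x_1<-r$ and $\pm x_2>r$ are treated in the same way.
\end{proof}

\section{Fermi curves}\label{sec:fermi}

We now describe $\F$ over the region $|\xi|\ge t_0$, with $t_0$ from Lemma~\ref{lem:dense}. A multiplier is called \emph{real} if $\rho=\bar\rho$.

\subsection{Non-real multipliers}

\begin{lemma}\label{lem:regular}
If $|\xi|\ge t_0$, no function in $\Sx_\xi$ has a singular zero.
\end{lemma}

\begin{proof}
Let $u\in\Sx_\xi$. By Lemma~\ref{lem:dense}, we may apply Lemma~\ref{lem:potential} with $G=\{u\ne0\}$ and $O=\RR^2$. This gives a map $W=S\circ\chi$ as in \eqref{eq:stoilow} on the whole plane, with $S$ entire and nonconstant, $\chi(0)=0$, and
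\begin{equation}\label{eq:comparable}
|u|/2\le|\re W|\le2|u|.
\end{equation}
We count the branch points of $W$, that is, the zeros of $S'\circ\chi$.

Let $R$ be large and $r=\max_{|x|\le R}|\chi(x)|$. Quasisymmetry yields $B_{3r}\subset\chi(B_{CR})$. Since $|u(x)|\le Ce^{\xi\cdot x}$, we have $|\re S|\le e^{CR}$ in $B_{3r}$, and hence $|S'|\le e^{CR}$ in $B_{2r}$. The constants may depend on $u$ but not on $R$. By Jensen's formula, $W$ has $O(R)$ branch points in $B_R$.

Suppose that $x_0$ is a singular zero of $u$. With $\zeta_i$ as in \eqref{eq:translates}, put
\[
\Lambda_\delta=\{n\in\ZZ^2:\ \max_i|\zeta_i^n-1|<\delta\}.
\]
We claim that, for some $\delta>0$, each disc $B_1(x_0+n)$ with $n\in\Lambda_\delta$ contains a branch point. Otherwise there are $n_j\in\Lambda_{1/j}$ such that
\[
W_j=e^{-\xi\cdot n_j}\big(W(\cdot+n_j)-i\im W(x_0+n_j)\big)
\]
has no branch point in $B_1(x_0)$. Write $W_j=S_j\circ\chi_j$ with $\chi_j(x_0)=0$ and $\chi_j(x_0+e_1)=1$. Along a subsequence, $\chi_j$ converges to a quasiconformal homeomorphism $\chi_*$, and the inverses converge too. By \eqref{eq:translates}, $e^{-\xi\cdot n_j}u(\cdot+n_j)\to u$ locally uniformly. Thus $\re S_j$ is locally bounded by \eqref{eq:comparable}. Since $\im S_j(0)=0$, we may assume that $S_j\to S_*$ locally uniformly.

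The map $S_*\circ\chi_*$ again satisfies \eqref{eq:comparable}, so its real part has the same nodal set as $u$. Hence $S_*$ is nonconstant and $S_*'(0)=0$. By Hurwitz's theorem, $S_j'$ has zeros tending to $0$. This contradiction proves the claim.

The set $\Lambda_\delta$ is a set of return times for a translation action on a compact group, so it is relatively dense in $\ZZ^2$. The number of branch points in $B_R$ is therefore at least a positive multiple of $R^2$ for large $R$. This contradicts the bound $O(R)$.
\end{proof}

\begin{lemma}\label{lem:pair}
If $|\xi|\ge t_0$, then $\F\cap\Log^{-1}(\xi)$ contains at most one conjugate pair of non-real multipliers.
\end{lemma}

\begin{proof}
Suppose that there are two pairs, with Bloch solutions $U,\bar U,U',\bar U'$. These are linearly independent, since their multipliers are distinct. The functions $\re(\alpha U+\alpha'U')$, $\alpha,\alpha'\in\CC$, then form a four-dimensional real space contained in $\Sx_\xi\cup\{0\}$.

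For $u$ in this space, let $W_u=w+i\tilde w$ on $B_{\eps_0}$, with $w=u/\psi$ and $\tilde w(0)=0$. The map $u\mapsto W_u$ is real-linear. Take points $0\ne x_j\to0$. The equations $W_u(0)=W_u(x_j)=0$ are three real conditions, so they have a solution $u_j$ of unit norm. We may assume that $u_j\to u\ne0$.

By unique continuation, $W_u$ has an isolated zero at $0$. On a small circle about $0$, its winding number equals that of $W_{u_j}$ for large $j$, and so it is at least two. Hence $0$ is a singular zero of $u$, contrary to Lemma~\ref{lem:regular}.
\end{proof}

\subsection{Real multipliers}

Let $\Rl$ be the set of all $\xi$ with $|\xi|\ge t_0$ such that $\F\cap\Log^{-1}(\xi)$ contains a real multiplier. This set is closed. We show that it breaks up into bounded pieces.

\begin{lemma}\label{lem:curve}
For every $r\ge t_0$, there is a Jordan curve in $\RR^2\setminus(\Rl\cup\overline{B_r})$ that surrounds $\overline{B_r}$. In particular, $\F\ne(\CC^*)^2$.
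\end{lemma}

\begin{proof}
For $|\xi|\ge t_0$, let $E_\xi$ be the finite-dimensional space of real solutions $u$ for which $e^{-\xi\cdot x}u$ is $2\ZZ^2$-periodic. Each such $u$ is a sum of four Bloch solutions with multipliers $(\pm e^{\xi_1},\pm e^{\xi_2})$. Hence $E_\xi\subset\Sx_\xi\cup\{0\}$, and $E_\xi\ne\{0\}$ exactly when $\xi\in\Rl$.

\emph{Step 1: a wave vector.} Let $0\ne u\in E_\xi$, and take $W=w+i\tilde w$ as in the proof of Lemma~\ref{lem:regular}. Now $\varphi$ is $2\ZZ^2$-periodic. Thus $\tilde w(x+n)=e^{\xi\cdot n}\tilde w(x)+b_n$ for $n\in2\ZZ^2$, with constants $b_n$. Since translations commute, $(e^{\xi\cdot n'}-1)b_n=(e^{\xi\cdot n}-1)b_{n'}$. As $\xi\ne0$, adding a constant to $\tilde w$ achieves $W(x+n)=e^{\xi\cdot n}W(x)$.

The winding number of $W$ around a period square whose boundary avoids the zeros is then zero. Hence $W$ has no zeros. We can write $W=e^\Theta$, where $\Theta$ is $K$-quasiregular and
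\begin{equation}\label{eq:phase}
\Theta(x)-\xi\cdot x-ik\cdot x\ \text{ is $2\ZZ^2$-periodic},\qquad |u|/2\le|\re e^\Theta|\le2|u|,
\end{equation}
for some $k\in\pi\ZZ^2$. We average the inequality $|\nabla\re\Theta|^2+|\nabla\im\Theta|^2\le2K\det D\Theta$ over a period square. The mean of the Jacobian is $\det(\xi,k)$, and we find
\begin{equation}\label{eq:k}
|\xi|^2+|k|^2\le2K\det(\xi,k),\qquad\text{so that}\qquad\frac{|\xi|}{2K}\le|k|\le2K|\xi|.
\end{equation}
The linear part of $\Theta$ is thus invertible, and $\Theta$ is proper of degree one. Being quasiregular, it is a homeomorphism.

\emph{Step 2: $|k|$ depends only on $u$.} Let $\Theta$ be any homeomorphism satisfying \eqref{eq:phase} with $k\in\pi\ZZ^2$. The components of the nodal set of $u$ are the curves $\{\im\Theta=\pi/2+j\pi\}$, $j\in\ZZ$. If $u(x)\ne0$ and $n\in2\ZZ^2$, exactly $|k\cdot n|/\pi$ of them separate $x$ from $x+n$. Hence $\nu(u):=|k|$ is determined by the nodal set.

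\emph{Step 3: $\nu$ is locally constant.} Let $\xi_j\to\xi$, and let $u_j\in E_{\xi_j}$ converge locally uniformly to $u\in E_\xi\setminus\{0\}$. Take $\Theta_j$ and $k_j$ from Step~1. By \eqref{eq:k}, every subsequence has a further subsequence with $k_j=k$ constant. By compactness, we may assume that $\Theta_j-\Theta_j(0)$ converges to a $K$-quasiconformal homeomorphism. After adding multiples of $2\pi i$, we may also assume that $\im\Theta_j(0)$ converges.

The functions $e^{-\re\Theta_j(0)}\re e^{\Theta_j}$ and $u_j$ both have nonzero limits. By \eqref{eq:phase}, $\re\Theta_j(0)$ is therefore bounded. A limit of the $\Theta_j$ then satisfies \eqref{eq:phase} for $u$, $\xi$ and $k$, and Step~2 gives $\nu(u)=|k|$. It follows that $\nu(u_j)=\nu(u)$ for all large $j$.

The set $E_\xi\setminus\{0\}$ is connected modulo sign, and $\nu(-u)=\nu(u)$. Hence $\nu$ takes a single value $\nu(\xi)$ on it. If $\xi_j\to\xi$ in $\Rl$, then functions $u_j\in E_{\xi_j}$ with $\max_{[0,2]^2}|u_j|=1$ have subsequences converging to nonzero elements of $E_\xi$. So $\nu$ is locally constant on $\Rl$.

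\emph{Step 4: the curve.} By \eqref{eq:k} and Step~3, the set $\overline{B_r}\cup\{\xi\in\Rl:\nu(\xi)\le2Kr\}$ is compact and disjoint from the closed set $\{\xi\in\Rl:\nu(\xi)>2Kr\}$. Choose a bounded smooth neighborhood of the first set whose closure misses the second. The outer boundary of its component containing $\overline{B_r}$ is the required curve.
\end{proof}

\subsection{Irreducibility}

For the standard facts on analytic sets and meromorphic functions used below, we refer to \cite{GrauertRemmert}.

\begin{theorem}\label{thm:fermi}
For every $\lambda\in\RR$, the Fermi variety is a nonempty curve of the form $\F_\lambda=X\cup\bar X$, where $X$ is irreducible and $\bar X=\{\bar\rho:\rho\in X\}$. If $X\ne\bar X$, then $\F_\lambda\cap\TT$ is nonempty and finite. In particular, $\F_\lambda$ is irreducible whenever $\lambda$ lies in the interior of a band or outside $\sigma(A_0)$.
\end{theorem}

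\begin{proof}
By Lemma~\ref{lem:curve}, $\F\neq(\CC^*)^2$. Suppose that $\F$ is empty, and let $f$ be the indicator function of $B_{\eps_0/2}$. Lemma~\ref{lem:entire} gives $v$ of compact support with $\LL_0v=f$. By unique continuation, $v$ vanishes outside $B_{\eps_0/2}$. Testing with the positive solution $\psi$ on $B_{\eps_0}$ yields $\int f\psi\,dx=0$, which is false. So $\F$ is a nonempty curve.

Let $X$ be an irreducible component and $\pi_X:\tilde X\to X$ its normalization. Then $\tilde X$ is a connected noncompact Riemann surface, and $\pi_X$ is proper and locally injective. The map
\[
L_X=\Log\circ\,\pi_X:\tilde X\to\RR^2
\]
is proper, so its image is closed, connected and unbounded.

Consider the open set $\mathcal U=\{|\xi|>t_0\}\setminus\Rl$. By Lemma~\ref{lem:pair}, each nonempty fiber of $\Log|_\F$ over $\mathcal U$ is a pair $\{\rho,\bar\rho\}$ with $\rho\ne\bar\rho$. Hence $L_X$ is locally injective over $\mathcal U$. By invariance of domain, it is a local homeomorphism there. Thus $L_X(\tilde X)\cap\mathcal U$ is open and closed in $\mathcal U$. For large $r$, the image of $L_X$ meets the curve $\gamma\subset\mathcal U$ of Lemma~\ref{lem:curve}, and therefore contains it.

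Let $X'$ be any other component. For large $r$, the images of $L_X$ and $L_{X'}$ both contain $\gamma$. Over each point of $\gamma$, the curve $X'$ then meets $X\cup\bar X$. Distinct irreducible curves meet in a countable set, so $X'=\bar X$. This proves that $\F=X\cup\bar X$.

Suppose now that $X\ne\bar X$. The singular points of $\F$ form a discrete set, which contains $X\cap\bar X$. Choose $\xi\in\gamma$ over which there is no singular point. Exactly one of the two points over $\xi$ lies in $X$. Thus $\xi$ has a single preimage under $L_X$, and $L_X$ is a local homeomorphism there. The degree of the proper map $L_X$ is therefore
\[
\deg L_X=\pm1 .
\]
In particular, $L_X$ is surjective, and $X$ meets $\TT=\Log^{-1}(0)$.

The involution $\iota$ in \eqref{eq:symmetries} is antiholomorphic and satisfies $\Log\circ\,\iota=-\Log$. If $\iota(X)=X$, it lifts to an orientation-reversing homeomorphism $\tilde\iota$ of $\tilde X$ with $L_X\circ\tilde\iota=-L_X$. Since $\xi\mapsto-\xi$ preserves the orientation of $\RR^2$, this would give $-\deg L_X=\deg L_X$, which is impossible. Hence $\iota$ exchanges $X$ and $\bar X$. As $\iota$ fixes $\TT$ pointwise, $\F\cap\TT$ is a compact subset of the discrete set $X\cap\bar X$, and so it is finite. The last assertion follows from the description of $\F\cap\TT$ in Section~\ref{sec:floquet}.
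\end{proof}

The definition of $\F_\lambda$ also makes sense for complex $\lambda$. The \emph{Bloch variety} is the set $\{(\rho,\lambda):\lambda\in\CC,\ \rho\in\F_\lambda\}$. It is an analytic hypersurface, by \eqref{eq:cramer} with $\lambda$ as an additional variable.

\begin{corollary}\label{cor:bloch}
The Bloch variety of $A_0$ is irreducible.
\end{corollary}

\begin{proof}
Let $X$ be a component and $O=\CC\setminus\{\lambda_j(0):j\in\NN\}$. By Theorem~\ref{thm:fermi}, $X$ does not lie over a single real $\lambda$. So it contains a point $(e^{ik},\lambda_*)$ with $\lambda_*\in O$. For $\lambda\in O$, let
\[
r(\lambda)=\inf\{|z|:\ z\in\CC,\ (e^{izk},\lambda)\in X\}\in(0,\infty].
\]
The complement of a hypersurface in $O\times\CC$ is pseudoconvex, so $-\log r$ is subharmonic in $O$ by Hartogs' theorem. It is finite at $\lambda_*$, and hence at almost every real $\lambda$. For almost every real $\lambda$, the slice of $X$ is therefore a nonempty curve, and it equals $\F_\lambda$ by Theorem~\ref{thm:fermi}. Two distinct components would thus share uncountably many disjoint curves. This is impossible for an analytic set of dimension at most one.
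\end{proof}

\section{Crystals with defects}\label{sec:defects}

Theorem~\ref{thm:fermi} enters the study of defects through the following lemma. It turns information at one point of the Fermi curve into compact support.

\begin{lemma}\label{lem:one_point}
Let $f\in H^{-1}(\RR^2)$ be real with compact support, and let $\rho_0\in\F$. Suppose that, for every bounded linear functional $\ell$ on $H^1(Y)$, the function $\ell(R_f)$ extends holomorphically to a neighborhood of $\rho_0$. Then $f=\LL_0v$ for some $v\in H^1(\RR^2)$ with compact support.
\end{lemma}

\begin{proof}
By \eqref{eq:cramer}, $\ell(R_f)$ is meromorphic on $(\CC^*)^2$. Its polar set is empty or a curve in $\F$, and hence a union of components of $\F$. Since $f$ is real, the hypothesis also holds at $\bar\rho_0$. By Theorem~\ref{thm:fermi}, every component contains $\rho_0$ or $\bar\rho_0$. So the polar set is empty for every $\ell$. By the uniform boundedness principle, $R_f$ is locally bounded, and it extends holomorphically across $\F$. We conclude with Lemma~\ref{lem:entire}.
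\end{proof}

\subsection{Absence of embedded eigenvalues}

\begin{theorem}\label{thm:embedded}
Let $\lambda$ lie in the interior of a band of $A_0$. Then every square-integrable solution of $\LL_0u=0$ in the exterior of a disc vanishes identically. In particular, $\lambda$ is not an eigenvalue of $A$.
\end{theorem}

\begin{proof}
We may assume that $u$ is real. After multiplication by a cutoff that equals one near infinity, Caccioppoli's inequality gives $u\in H^1(\RR^2)$, and $f=\LL_0u$ has compact support. The set $\F\cap\TT$ has measure zero in $\TT$. Hence $P^{-1}\hat f=\hat u$ almost everywhere, and this function is locally square integrable on $\RR^2$.

The compact real-analytic set $\F\cap\TT$ is infinite, so it contains an analytic arc. Choose a point $\rho_0$ of the arc at which $\F$ is nonsingular. Near $\rho_0$ there are holomorphic coordinates $(s,\tau)$ such that $\TT$ corresponds to real $(s,\tau)$ and $\F=\{s=0\}$. If $\ell(R_f)$ had a pole there, it would equal $s^{-m}h(s,\tau)$, with $m\ge1$, $h$ holomorphic and $h(0,\cdot)\not\equiv0$. This is not square integrable on $\TT$.

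Lemma~\ref{lem:one_point} now gives $v$ of compact support with $\LL_0v=f$. Then $\hat v=\hat u$ almost everywhere, so $u$ vanishes near infinity. Both assertions follow by unique continuation, for $\LL_0$ and for $\LL$, respectively.
\end{proof}

\begin{remark}\label{rem:sharp}
The endpoints of the bands must be excluded in Theorems~\ref{thm:fermi} and~\ref{thm:embedded}. For $A_0=-\Delta$ and $\lambda=0$, the Fermi curve has the two components $k_2=\pm ik_1$. Moreover, $\re z^{-2}$ is square integrable outside the unit disc. It continues inside as a $C^1$ solution with a constant potential, namely as a multiple of $J_2(b|z|)\cos(2\arg z)$ with $J_1(b)=0$, $b>0$. The dimension matters too. In $\RR^3$, a H\"older continuous matrix $a$ can support an eigenfunction with compact support \cite{Filonov}.
\end{remark}

\subsection{Estimates for the stability constant}

We first need a bound for the periodic operator that tolerates arbitrary singularities of the Fermi curve. For $f\in H^{-1}(\RR^2)$ with compact support, let $|f|_l$ be the norm of $\hat f$ in $C^l([-2\pi,2\pi]^2;H^{-1}_{\rm per})$. Differentiating \eqref{eq:floquet} shows that
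\begin{equation}\label{eq:Cl}
|f|_l\le C_lN^{l+1}\|f\|_{H^{-1}}\quad\text{if }\operatorname{supp}f\subset\overline{\Omega_N}.
\end{equation}

\begin{lemma}\label{lem:division}
There are $l\in\NN$ and $C>0$ such that every $v\in H^1(\RR^2)$ with compact support satisfies
\[
\|v\|_{H^1(Y+n)}\le C(1+|n|)^l\,|\LL_0v|_l\quad\text{for all }n\in\ZZ^2 .
\]
\end{lemma}

\begin{proof}
Let $f=\LL_0v$. The integrand in \eqref{eq:floquet} is periodic in $k$. We split the integral by a finite smooth partition of unity, such that \eqref{eq:cramer} holds near the support of each member $\zeta$. By Theorem~\ref{thm:fermi}, $D\not\equiv0$. The division theorem of \L ojasiewicz \cite{Lojasiewicz} states that, for such an analytic function, there is a distribution $T$ with $DT=1$. Since $D\hat v=Q\hat f$, we have in $H^1(Y)$
\[
\int\zeta(k)e^{ik\cdot(x+n)}\hat v(k)\,dk=\big\langle T,\ \zeta e^{ik\cdot(x+n)}Q\hat f\big\rangle .
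\]
The distribution $T$ has finite order near the support of $\zeta$, and the claim follows.
\end{proof}

The next lemma rules out waves that are almost trapped by the defect. Unlike Theorem~\ref{thm:embedded}, it includes the endpoints of the bands.

\begin{lemma}\label{lem:quasimodes}
Suppose that $\lambda\in\sigma(A_0)$ or that $\lambda$ is not an eigenvalue of $A$. Then there are $m\ge0$ and $C>0$ such that, for all $N\ge2$,
\begin{equation}\label{eq:quasimodes}
\|v\|_{H^1(\RR^2)}\le CN^m\|\LL v\|_{H^{-1}(\RR^2)}\quad\text{for all }v\in H^1(\RR^2)\text{ supported in }\overline{\Omega_N}.
\end{equation}
If $\lambda\notin\sigma(A_0)$, one can take $m=0$.
\end{lemma}

\begin{proof}
We use two observations. First, $(\LL_0-\LL)v$ is supported in $\overline B$, and its $H^{-1}$-norm is at most $C\|v\|_{H^1(B)}$. Second, if $v_j$ is bounded in $H^1_{\rm loc}$ and $\LL v_j\to0$ in $H^{-1}$, then a subsequence converges strongly in $H^1_{\rm loc}$. This follows from Rellich's theorem and Caccioppoli's inequality.

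If $\lambda\notin\sigma(A_0)$, then $\|v\|_{H^1}\le C(\|\LL v\|_{H^{-1}}+\|v\|_{H^1(B)})$. A sequence with $\|v_j\|_{H^1}=1$ and $\LL v_j\to0$ would thus have a nonzero limit, which would be an eigenfunction of $A$. This proves \eqref{eq:quasimodes} with $m=0$.

Let $\lambda\in\sigma(A_0)$, and suppose that \eqref{eq:quasimodes} fails for every $m$. Then there are $N_j\ge2$ and real $v_j\ne0$, supported in $\overline{\Omega_{N_j}}$, such that $r_j=\LL v_j$ satisfies $\|r_j\|_{H^{-1}}\le N_j^{-j}\|v_j\|_{H^1}$. We write
\[
\LL_0v_j=f_j+r_j,\qquad f_j=(\LL_0-\LL)v_j .
\]
Summing the squared estimate of Lemma~\ref{lem:division} over the cells of $\Omega_{N_j}$ and using \eqref{eq:Cl}, we obtain
\[
\|v_j\|_{H^1}\le CN_j^{l+1}\big(\|v_j\|_{H^1(B)}+N_j^{l+1-j}\|v_j\|_{H^1}\big).
\]
For large $j$, the last term can be absorbed. We normalize $\|v_j\|_{H^1(B)}=1$, so that $\|r_j\|_{H^{-1}}\le CN_j^{l+1-j}$. By \eqref{eq:Cl}, $|r_j|_s\to0$ for every $s\in\NN$.

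Lemma~\ref{lem:division} now shows that $v_j$ is bounded in $H^1_{\rm loc}$. Along a subsequence, $v_j\to v$ in $H^1_{\rm loc}$, where $\LL v=0$ and $\|v\|_{H^1(B)}=1$. Hence $f_j\to f=(\LL_0-\LL)v$ in $H^{-1}$, and
\begin{equation}\label{eq:all_orders}
|\LL_0v_j-f|_s\to0\quad\text{for every }s\in\NN.
\end{equation}

Since $\lambda\in\sigma(A_0)$, there is $k_0\in[-\pi,\pi]^2$ with $e^{ik_0}\in\F$. Let $\mathcal O$ be the ring of holomorphic germs at $k_0$, with maximal ideal $\mathfrak m$, and take $D,Q$ from \eqref{eq:cramer}. For a bounded functional $\ell$ on $H^1(Y)$, put
\[
h=\ell\big(e^{ik\cdot x}Q\hat f\big),\qquad h_j=\ell\big(e^{ik\cdot x}Q\,\widehat{\LL_0v_j}\big)=D\,\ell\big(e^{ik\cdot x}\hat v_j\big).
\]
Each $\hat v_j$ is entire, so $h_j\in D\mathcal O$. By \eqref{eq:all_orders}, all Taylor coefficients of $h_j$ at $k_0$ converge to those of $h$. Subspaces of the finite-dimensional space $\mathcal O/\mathfrak m^s$ are closed, and therefore $h\in D\mathcal O+\mathfrak m^s$ for every $s$. By Krull's intersection theorem, the intersection of these ideals is $D\mathcal O$. So $\ell(R_f)=h/D$ is holomorphic near $e^{ik_0}$.

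Lemma~\ref{lem:one_point} gives $v'$ of compact support with $\LL_0v'=f$. We apply Lemma~\ref{lem:division} to $v_j-v'$ and use \eqref{eq:all_orders}, which shows that $v=v'$. Thus $v$ is a nonzero solution of $\LL v=0$ with compact support. This contradicts unique continuation.
\end{proof}

We now return to the Helmholtz problem. The remaining difficulty is that the impedance condition controls $u$ only in $L^2(\partial\Omega_N)$, while $a$ may be rough up to the boundary.

\begin{theorem}\label{thm:stability}
Let $V=V_0=0$ and $\omega>0$. The following statements hold with constants independent of $N\ge2$.\\
(i) If $\omega^2\in\sigma(A_0)$, there are $C$ and $p$ such that the solution of \eqref{eq:weak} satisfies
\begin{equation}\label{eq:stability}
\|u\|_{H^1(\Omega_N)}\le CN^p\|F\|_* .
\end{equation}
In particular, $\Cs(N)\le CN^p$.\\
(ii) If $\omega^2\notin\sigma(A_0)$ and $\omega^2$ is not an eigenvalue of $A$, then \eqref{eq:stability} holds with $p=0$.\\
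(iii) If $\omega^2\notin\sigma(A_0)$ and $\omega^2$ is an eigenvalue of $A$, then $\Cs(N)\ge e^{\gamma N}$ for some $\gamma>0$ and all large $N$.
\end{theorem}

\begin{proof}
Write $\Omega=\Omega_N$, and let $\sesH_0$ be the form $\sesH$ without its boundary term. We prove (i) and (ii) together. By the Fredholm alternative, the a priori estimate also gives existence. Suppose that $\|u\|_{H^1(\Omega)}=1$ and $\|F\|_*\le\delta$ for some $\delta\in(0,1]$. We must bound $\delta$ from below.

The imaginary and real parts of $\sesH(u,u)=F(u)$ give
\begin{equation}\label{eq:energy}
\|u\|_{L^2(\partial\Omega)}^2\le C\delta,\qquad1\le C\big(\|u\|_{L^2(\Omega)}^2+\delta\big).
\end{equation}
Let $\Sigma_\delta$ be the set of points in $\Omega$ within distance $\delta$ of $\partial\Omega$, and let $\eta=\min\{1,\operatorname{dist}(\cdot,\partial\Omega)/\delta\}$. Integrating in the normal direction, we find
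\[
\|u\|_{L^2(\Sigma_\delta)}\le C\big(\delta^{1/2}\|u\|_{L^2(\partial\Omega)}+\delta\|\nabla u\|_{L^2(\Omega)}\big)\le C\delta,
\]
and hence $\|(1-\eta)u\|_{H^1(\Omega)}\le C$.

By Lemma~\ref{lem:quasimodes}, the map $\LL v\mapsto(v,u)_\Omega$, for $v\in H^1_0(\Omega_{N+1})$, is a functional of norm at most $CN^m$ on a subspace of $H^{-1}(\RR^2)$. By the Hahn--Banach theorem, there is $z\in H^1(\RR^2)$ with
\[
\|z\|_{H^1}\le CN^m,\qquad\LL z=u\mathbf 1_\Omega\quad\text{in }\Omega_{N+1}.
\]
Meyers' theorem \cite{Meyers} gives an exponent $r>2$ such that the $W^{1,r}$-norm of $z$ on $B_{1/2}(x)$, $x\in\overline\Omega$, is at most $C(\|z\|_{H^1(B_1(x))}+\|\LL z\|_{L^2(B_1(x))})$. We cover $\Sigma_\delta$ by such discs with bounded overlap, apply H\"older's inequality on each, and sum the squares. This yields
\[
\|z\|_{H^1(\Sigma_\delta)}\le C\delta^sN^m,\qquad s=1/2-1/r.
\]

Since $\eta u\in H^1_0(\Omega)$, the equations for $z$ and $u$ imply that
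\[
(\eta u,u)_\Omega=\sesH_0(\eta u,z)=F(z)+i\omega(\beta u,z)_{\partial\Omega}-\sesH_0((1-\eta)u,z).
\]
The trace inequality holds uniformly in $N$. Therefore
\[
\|u\|_{L^2(\Omega)}^2\le C\delta^2+CN^m(\delta+\delta^{1/2}+\delta^s)\le CN^m\delta^s .
\]
With \eqref{eq:energy}, we conclude that $1\le CN^m\delta^s$. This proves \eqref{eq:stability} with $p=m/s$.

In case (iii), let $v$ be an eigenfunction. Then $f=\LL_0v$ has compact support, and $R_f$ is holomorphic near $\TT$. Hence the $H^1$-norms of $v$ on the cells decay exponentially. Let $v_N=\eta v$, with $\eta$ as above for $\delta=1$. Then $\|\sesH(v_N,\cdot)\|_*\le Ce^{-2\gamma N}$ for some $\gamma>0$. The form $\sesH+2(\kappa^2\cdot,\cdot)_\Omega$ is uniformly coercive, so there is $y_N$ with
\[
\sesH(y_N,\cdot)+2(\kappa^2y_N,\cdot)_\Omega=\sesH(v_N,\cdot),\qquad\|y_N\|_{H^1(\Omega)}\le Ce^{-2\gamma N}.
\]
The function $v_N-y_N$ solves \eqref{eq:weak} with source $2\kappa^2y_N$ and $g=0$, and its norm tends to $\|v\|_{H^1}>0$. This proves (iii).
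\end{proof}

\subsection{Application to the ACMS method}

We take $a$ scalar, as in \cite{GHS}, and decompose $\Omega_N$ into its unit cells $\Omega_j$. We assume that the Dirichlet problem for the Helmholtz equation is uniquely solvable on every cell, as the definition of the method requires. Only finitely many different cells occur, so the local solution operators are uniformly bounded.

For $v\in H^1(\Omega_N)$, let $v_\Gamma$ be the function that agrees with $v$ on all cell boundaries and solves the homogeneous Helmholtz equation in each cell. Let $V_{\Gamma,I}$ consist of those functions $v_\Gamma$ whose trace on every edge $e\simeq(0,1)$ is an affine function plus a combination of the edge modes $\sin(j\pi\,\cdot)$, $1\le j\le I$. The ACMS interface approximation $u_{\Gamma,I}$ is the Galerkin solution of \eqref{eq:weak} in $V_{\Gamma,I}$. The remaining part $u-u_\Gamma$ solves independent cell problems and does not involve $\Cs$.

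Let $z_y$ solve the adjoint problem $\sesH(\cdot,z_y)=(\cdot,y)_{\Omega_N}$, and set
\[
\sigma^*=\sup_{\|y\|_{L^2}=1}\ \inf_{v\in V_{\Gamma,I}}\|(z_y)_\Gamma-v\|_{H^1(\Omega_N)} .
\]
By \cite[Section~4.2]{GHS}, there are $\sigma_0,C>0$, depending only on $\omega$ and the bounds in Assumption~\ref{ass}, with the following property. If $\sigma^*\le\sigma_0$, then $u_{\Gamma,I}$ exists, is unique, and satisfies
\begin{equation}\label{eq:quasiopt}
\|u_\Gamma-u_{\Gamma,I}\|_{H^1(\Omega_N)}\le C\inf_{v\in V_{\Gamma,I}}\|u_\Gamma-v\|_{H^1(\Omega_N)} .
\end{equation}

\begin{corollary}\label{cor:acms}
In cases (i) and (ii) of Theorem~\ref{thm:stability}, there are $C$ and $p'$, independent of $N$, such that the interface problem is well posed and \eqref{eq:quasiopt} holds for all $I\ge CN^{p'}$. In case (ii), one can take $p'=0$.
\end{corollary}

\begin{proof}
Let $z=z_y$ with $\|y\|_{L^2}=1$. The function $\bar z$ solves \eqref{eq:weak} with source $\bar y$, so $\|z\|_{H^1}\le CN^p$. Let $\Omega_j^+$ be the rectangle formed by the cells that touch $\Omega_j$. We apply Gr\"oger's $W^{1,r}$-estimate for the Neumann problem \cite{Groger} on $\Omega_j^+$ to a cutoff of $z$. This gives $r>2$ such that, uniformly in $j$ and $N$,
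\[
\|z\|_{W^{1,r}(\Omega_j)}\le C\big(\|z\|_{H^1(\Omega_j^+)}+\|y\|_{L^2(\Omega_j^+)}\big).
\]

Fix $0<s<1/2-1/r$. The left-hand side controls the norm of $z$ in $H^{1/2+s}(e)$ for each edge $e$ of $\Omega_j$. After subtraction of the affine interpolant, the sine coefficients $b_i$ of the trace therefore satisfy $\sum_ii^{1+2s}|b_i|^2\le C\|z\|_{W^{1,r}(\Omega_j)}^2$, whereas the squared norm in $H^{1/2}_{00}(e)$ is equivalent to $\sum_ii|b_i|^2$ \cite[Chapter~1]{LionsMagenes}. Truncation after $I$ terms leaves an error of at most $CI^{-s}\|z\|_{W^{1,r}(\Omega_j)}$ in $H^{1/2}_{00}(e)$. We extend these errors into the cells and sum the squares. It follows that $\sigma^*\le CN^pI^{-s}$, which gives the claim with $p'=p/s$.
\end{proof}

\begin{remark}
The periodic example in \cite[Section~5.4]{GHS} has constant $c$ and a coefficient $a$ with the values $1$ and $12$. It has no defect, so case (iii) cannot occur. For every such crystal, $\Cs(N)$ is polynomially bounded at every frequency. More generally, in cases (i) and (ii), the factor $\log\Cs$ in the resolution conditions of \cite{CHW,MAS,Peterseim} is $O(\log N)$.
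\end{remark}

\section*{Conclusions}

We proved that the Fermi curve of a real planar periodic medium is irreducible away from the endpoints of the bands, with no regularity assumption on the coefficients. As a result, a local defect cannot bind a wave inside a band. The stability constant of a finite sample grows faster than every power of its size only at the eigenfrequencies of the defect in the gaps. At all other frequencies, the ACMS method is quasi-optimal with polynomially many edge modes, whenever its cell problems are well posed.

The proof relies on nodal sets. It therefore does not cover non-real spectral parameters in Theorem~\ref{thm:fermi}, or media with complex coefficients. The exponent in Theorem~\ref{thm:stability} is obtained by compactness and may depend on the medium and on the frequency. Its optimal value remains to be determined, as does the behavior of crystals with line defects.

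\begin{thebibliography}{99}\small

\bibitem{Alessandrini} G.~Alessandrini, \emph{Strong unique continuation for general elliptic equations in 2D}, J. Math. Anal. Appl., 386 (2012), pp.~669--676.

\bibitem{AIM} K.~Astala, T.~Iwaniec, and G.~Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem{ALP} K.~Astala, M.~Lassas, and L.~P\"aiv\"arinta, \emph{Calder\'on's inverse problem for anisotropic conductivity in the plane}, Comm. Partial Differential Equations, 30 (2005), pp.~207--224.

\bibitem{AP} K.~Astala and L.~P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math., 163 (2006), pp.~265--299.

\bibitem{BKT} D.~B\"attig, H.~Kn\"orrer, and E.~Trubowitz, \emph{A directional compactification of the complex Fermi surface}, Compositio Math., 79 (1991), pp.~205--229.

\bibitem{BirmanSuslina} M.~Sh. Birman and T.~A. Suslina, \emph{A periodic magnetic Hamiltonian with a variable metric. The problem of absolute continuity}, Algebra i Analiz, 11 (1999), no.~2, pp.~1--40.

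\bibitem{ChaumontSpence} T.~Chaumont-Frelet and E.~A. Spence, \emph{Scattering by finely layered obstacles: frequency-explicit bounds and homogenization}, SIAM J. Math. Anal., 55 (2023), pp.~1319--1363.

\bibitem{CHW} Y.~Chen, T.~Y. Hou, and Y.~Wang, \emph{Exponentially convergent multiscale methods for 2D high frequency heterogeneous Helmholtz equations}, Multiscale Model. Simul., 21 (2023), pp.~849--883.

\bibitem{FKT} J.~Feldman, H.~Kn\"orrer, and E.~Trubowitz, \emph{Riemann Surfaces of Infinite Genus}, American Mathematical Society, 2003.

\bibitem{FigotinKlein} A.~Figotin and A.~Klein, \emph{Localized classical waves created by defects}, J. Stat. Phys., 86 (1997), pp.~165--177.

\bibitem{Filonov} N.~Filonov, \emph{Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci., 106 (2001), pp.~3078--3086.

\bibitem{GHLS} E.~Giammatteo, A.~Heinlein, P.~L. Lederer, and M.~Schlottbom, \emph{High-order discretized ACMS method for the simulation of finite-size two-dimensional photonic crystals}, arXiv:2410.07723, 2024.

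\bibitem{GHS} E.~Giammatteo, A.~Heinlein, and M.~Schlottbom, \emph{An extension of the approximate component mode synthesis method to the heterogeneous Helmholtz equation}, arXiv:2303.06671, 2023.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GPS} I.~G. Graham, O.~R. Pembery, and E.~A. Spence, \emph{The Helmholtz equation in heterogeneous media: a priori bounds, well-posedness, and resonances}, J. Differential Equations, 266 (2019), pp.~2869--2923.

\bibitem{GrahamSauter} I.~G. Graham and S.~A. Sauter, \emph{Stability and finite element error analysis for the Helmholtz equation with variable coefficients}, Math. Comp., 89 (2020), pp.~105--138.

\bibitem{GrauertRemmert} H.~Grauert and R.~Remmert, \emph{Coherent Analytic Sheaves}, Springer, 1984.

\bibitem{Groger} K.~Gr\"oger, \emph{A $W^{1,p}$-estimate for solutions to mixed boundary value problems for second order elliptic differential equations}, Math. Ann., 283 (1989), pp.~679--687.

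\bibitem{HoangRadosz} V.~Hoang and M.~Radosz, \emph{Absence of bound states for waveguides in two-dimensional periodic structures}, J. Math. Phys., 55 (2014), 033506.

\bibitem{Hormander} L.~H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.

\bibitem{Joannopoulos} J.~D. Joannopoulos, S.~G. Johnson, J.~N. Winn, and R.~D. Meade, \emph{Photonic Crystals: Molding the Flow of Light}, 2nd ed., Princeton University Press, 2008.

\bibitem{KOS} R.~Kenyon, A.~Okounkov, and S.~Sheffield, \emph{Dimers and amoebae}, Ann. of Math., 163 (2006), pp.~1019--1056.

\bibitem{KT} H.~Kn\"orrer and E.~Trubowitz, \emph{A directional compactification of the complex Bloch variety}, Comment. Math. Helv., 65 (1990), pp.~114--149.

\bibitem{Krichever} I.~M. Krichever, \emph{Spectral theory of two-dimensional periodic operators and its applications}, Russian Math. Surveys, 44 (1989), no.~2, pp.~145--225.

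\bibitem{Kuchment} P.~Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc., 53 (2016), pp.~343--414.

\bibitem{KV} P.~Kuchment and B.~Vainberg, \emph{On absence of embedded eigenvalues for Schr\"odinger operators with perturbed periodic potentials}, Comm. Partial Differential Equations, 25 (2000), pp.~1809--1826.

\bibitem{KukavicaXu} I.~Kukavica and Q.~Xu, \emph{The sharp logarithmic loss in vanishing order for real planar Schr\"odinger equations}, arXiv:2611.33801, 2026.

\bibitem{LSW} D.~Lafontaine, E.~A. Spence, and J.~Wunsch, \emph{For most frequencies, strong trapping has a weak effect in frequency-domain scattering}, Comm. Pure Appl. Math., 74 (2021), pp.~2025--2063.

\bibitem{LionsMagenes} J.-L. Lions and E.~Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications I}, Springer, 1972.

\bibitem{Liu} W.~Liu, \emph{Irreducibility of the Fermi variety for discrete periodic Schr\"odinger operators and embedded eigenvalues}, Geom. Funct. Anal., 32 (2022), pp.~1--30.

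\bibitem{LMNN} A.~Logunov, E.~Malinnikova, N.~Nadirashvili, and F.~Nazarov, \emph{The Landis conjecture on exponential decay}, Invent. Math. (2025); arXiv:2007.07034.

\bibitem{Lojasiewicz} S.~\L ojasiewicz, \emph{Sur le probl\`eme de la division}, Studia Math., 18 (1959), pp.~87--136.

\bibitem{MAS} C.~Ma, C.~Alber, and R.~Scheichl, \emph{Wavenumber explicit convergence of a multiscale generalized finite element method for heterogeneous Helmholtz problems}, SIAM J. Numer. Anal., 61 (2023), pp.~1546--1584.

\bibitem{Meyers} N.~G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa, 17 (1963), pp.~189--206.

\bibitem{Peterseim} D.~Peterseim, \emph{Eliminating the pollution effect in Helmholtz problems by local subscale correction}, Math. Comp., 86 (2017), pp.~1005--1036.

\bibitem{SauterTorres} S.~Sauter and C.~Torres, \emph{Stability estimate for the Helmholtz equation with rapidly jumping coefficients}, Z. Angew. Math. Phys., 69 (2018), 139.

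\bibitem{ShargorodskySobolev} E.~Shargorodsky and A.~V. Sobolev, \emph{Quasiconformal mappings and periodic spectral problems in dimension two}, J. Anal. Math., 91 (2003), pp.~67--103.

\bibitem{Shipman} S.~P. Shipman, \emph{Eigenfunctions of unbounded support for embedded eigenvalues of locally perturbed periodic graph operators}, Comm. Math. Phys., 332 (2014), pp.~605--626.

\end{thebibliography}

\end{document}
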